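\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\ric}{\mathrm{Rc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathbf{tr}}
\newcommand{\ham}{\mathbf H}
\newcommand{\lag}{\mathbf L}
\newcommand{\R}{\mathbf R}
\newcommand{\m}{\mathfrak m}
\newcommand{\Li}{\mathcal L}
\newcommand{\sn}{\mathfrak s}

\begin{document}

\title[Volume comparison without volume distortion]{Volume comparison for Hamiltonian systems without volume distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Volume comparison on a Finsler manifold, like displacement convexity for a Hamiltonian system, normally requires control of the volume distortion in addition to a Ricci curvature bound. In this paper, we show that Bishop's theorem requires no such control. Every forward complete Finsler $n$-manifold with Ricci curvature at least $n-1$ has Busemann volume at most that of the round sphere, and we determine the equality case. Milnor's growth theorem, Anderson's finiteness theorem, and precompactness in measure of non-collapsed manifolds also hold with no assumption on the distortion. On the other hand, the Bishop-Gromov and Lichnerowicz inequalities fail. The positive results rest on a sharp inequality which, for general Tonelli Hamiltonians, characterizes lower bounds on the trace of the curvature.
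\end{abstract}

\maketitle

\section{Introduction}

On a Riemannian manifold, a lower bound on the Ricci curvature is a statement about volume. It gives the comparison theorems of Bishop and Gromov, and it is equivalent to convexity of the entropy along displacement interpolations \cite{CoMcSc,StVo}. The Ricci curvature also makes sense for a Finsler metric and, by \cite{AgGa}, for any fibrewise convex Hamiltonian $\ham$, where it is the trace $\tr(\R)$ of the curvature operator. In this paper, we ask what this trace, by itself, says about volume.

The difficulty is that a Hamiltonian does not single out one volume form. It defines a different one for each covector. The logarithm of the ratio between a fixed measure and these volume forms is a function $v$ on $T^*M$, called the volume distortion. It was shown by Lee \cite{Le} that the second derivative of the entropy along a smooth displacement interpolation $\mu_t$ satisfies
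\begin{equation}\label{lee}
\frac{d^2}{dt^2}\mathrm{Ent}(\mu_t)\geq\int\Big(\tr(\R)-\frac{d^2v}{dt^2}\Big)d\mu_0,
\end{equation}
where the integrand is evaluated along the trajectories of the interpolation. Thus the curvature enters only in combination with $v$.

The same is true of the volume comparison theorems in Finsler geometry. There the derivative of $-v$ along geodesics is called the $S$-curvature. The theorem of Shen \cite{Sh1} assumes a bound on the $S$-curvature. Those of Ohta \cite{Oh1} assume a bound on a weighted Ricci curvature, into which $v$ is built, and so do their extensions to Hamiltonians and Lagrangians \cite{Oh2,As}. The estimates in \cite{Wu,ZhSh} involve the distortion or the uniformity constant of the norms. Compare the bounds on the potential in the Bakry-Emery theory \cite{WeWy}. In contrast, the Bonnet-Myers theorem needs only the Ricci curvature \cite{Au}. To our knowledge, it was not known whether a Finsler manifold with $\ric\geq n-1$ has its volume bounded in terms of $n$.

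We prove that it does, with the sharp constant:
\[
\ric\geq n-1\quad\Longrightarrow\quad\vol(M)\leq\vol(S^n).
\]
Here $\vol$ is the Busemann volume, and the metric need not be reversible.

A displacement interpolation follows a Lagrangian submanifold of $T^*M$. We follow open subsets of $T^*M$ instead, so that both endpoints of a minimizer vary. The Jacobian of the endpoint map then contains one factor $e^v$ for each end. The Cauchy-Schwarz inequality separates the two ends, and the integral of $e^{2v}$ over a unit ball of covectors is exactly the volume of the unit ball of vectors. This is the quantity which the Busemann volume normalizes. The distortion can also be cancelled by a cross-ratio. This gives a characterization of Ricci curvature bounds in which no reference measure appears (Theorem \ref{main}). Finally, we show by examples that relative volume comparison does fail (Theorem \ref{example}).

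Integrating a comparison inequality against the invariant Liouville measure is an idea of Green \cite{Gr} and Berger \cite{Be}. Volumes of Finsler manifolds were studied by phase space methods in \cite{Du} and, for constant flag curvature, in \cite{KiYi,KiMi}. The relation between curvature and cross-ratios of Lagrangian subspaces is taken from \cite{AgZe}.

The paper is organized as follows. Section \ref{MR} contains the definitions and the statements. In section \ref{CJ}, we express the Jacobian of the endpoint map in a canonical frame, and we use it in section \ref{PM} to prove Theorem \ref{main}. Section \ref{FM} deals with Finsler manifolds and the Bishop inequality. The lower bound for the volume of balls is proved in section \ref{LB}, and the examples are constructed in section \ref{EX}.

\section{Main Results}\label{MR}

All manifolds are connected and without boundary. We begin with a closed $n$-manifold $M$ and a smooth Lagrangian $\lag:[0,T]\times TM\to\Real$ which satisfies the Tonelli conditions:
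\begin{itemize}
\item the fibrewise Hessian of $\lag$ is positive definite,
\item $\lag$ is super-linear on the fibres,
\item the flow $\Phi_{t,s}$ of the corresponding Hamiltonian $\ham$ is complete.
\end{itemize}
Let $\R^t$ be the curvature operator of $\ham$, which is recalled in section \ref{CJ}. Given $s<t$, almost every pair $(x,y)$ is joined by a unique action minimizer $\gamma_{xy}:[s,t]\to M$.

Let $\m$ be a smooth positive measure on $M$. It induces a Lebesgue measure $\m_x$ on each tangent space. For a function $a$ on $TM$ we set
\[
\|a\|^2=\int_M\int_{T_xM}a^2\,d\m_x\,d\m(x).
\]
Let $I(X;Y)\in[0,\infty]$ denote the mutual information of two random variables, that is, the relative entropy of their joint law with respect to the product of their laws. Let $\sn_K$ be the solution of $\ddot\sn+K\sn=0$ with $\sn(0)=0$ and $\dot\sn(0)=1$.

\begin{thm}\label{main}
Let $K$ be a constant with $KT^2<\pi^2$. The following are equivalent.
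\begin{enumerate}
\item $\tr(\R^t)\geq nK$ on $T^*M$ for all $t$ in $[0,T]$.
\item For all $s<t$ in $[0,T]$ and all Borel functions $a,b\geq0$ on $TM$,
\[
\int_{M\times M}a(\dot\gamma_{xy}(s))\,b(\dot\gamma_{xy}(t))\,d\m(x)\,d\m(y)\leq\sn_K(t-s)^n\,\|a\|\,\|b\|.
\]
\item Let $t_0<t_1<t_2<t_3$ be in $[0,T]$. Let $\gamma$ be a random minimizer on $[t_0,t_3]$ whose pair of endpoints has an absolutely continuous law, and let $\gamma_i=\gamma(t_i)$. Then
\[
\begin{split}
I(\gamma_0;\gamma_3)+I(\gamma_1;\gamma_2)\geq{}&I(\gamma_0;\gamma_2)+I(\gamma_1;\gamma_3)\\
&+n\log\frac{\sn_K(t_2-t_0)\,\sn_K(t_3-t_1)}{\sn_K(t_3-t_0)\,\sn_K(t_2-t_1)}.
\end{split}
\]
\end{enumerate}
\end{thm}

Unlike (\ref{lee}), neither (2) nor (3) contains the volume distortion. Condition (3) involves only the positions of the minimizer and the class of null sets. For $K=0$ and equally spaced times, its last term is $n\log(4/3)$.

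Next, let $(M,F)$ be a forward complete Finsler manifold of dimension $n\geq2$, not necessarily compact. The norms are smooth and strongly convex away from the zero section. We do not assume that $F$ is reversible, so the distance $d$ need not be symmetric. Let $B(x,r)=\{y\,|\,d(x,y)\leq r\}$. The diameter of a set is the supremum of $d$ over its ordered pairs. We write $\ric\geq(n-1)K$ if this inequality holds on all unit vectors.

The Busemann volume $\vol$ is the measure which gives each unit ball $\{F\leq1\}\subset T_xM$ the volume $\omega_n$ of the Euclidean unit ball. For reversible metrics it is the $n$-dimensional Hausdorff measure. If $K>0$, we redefine $\sn_K$ to be zero beyond $\pi/\sqrt K$. The volume of a ball in the model space is then
\[
V_K(r)=n\omega_n\int_0^r\sn_K(\ell)^{n-1}d\ell.
\]

\begin{thm}\label{bishop}
Assume that $\ric\geq(n-1)K$. Then, for all Borel functions $f,h\geq0$ on $M$ and $k\geq0$ on $[0,\infty)$,
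\[
\int_{M\times M}k(d(x,y))f(x)h(y)\,d\vol(x)\,d\vol(y)\leq\|f\|_{L^2}\|h\|_{L^2}\int_0^\infty k\,dV_K.
\]
\end{thm}

On a closed manifold, this says that Bishop's inequality holds on average at every radius.

\begin{cor}\label{average}
Assume that $M$ is closed and $\ric\geq(n-1)K$. Let $r>0$ satisfy $Kr^2\leq\pi^2$. Then
\[
\frac1{\vol(M)}\int_M\vol(B(x,r))\,d\vol(x)\leq V_K(r).
\]
Equality holds if and only if the flag curvature is identically $K$, the $S$-curvature vanishes, and all geodesics of length $r$ are minimizing.
\end{cor}

\begin{cor}\label{sphere}
If $\ric\geq n-1$, then
\[
|\pi_1(M)|\,\vol(M)\leq\vol(S^n).
\]
Moreover, $\vol(M)=\vol(S^n)$ if and only if the flag curvature is identically $1$, the $S$-curvature vanishes, and all geodesics of length $\pi$ are minimizing. If $F$ is reversible, this happens only for the round sphere.
\end{cor}

Reversibility is needed in the last sentence. The Katok metrics have flag curvature $1$, and their unit balls are translates of the round ones \cite{BaRoSh}, so they have the volume of the round sphere. For reversible metrics, the Holmes-Thompson volume is at most the Busemann volume by the Blaschke-Santal\'o inequality (see \cite{Du}). Hence the above upper bounds hold for it as well.

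On an open manifold the distortion can be unbounded, so that even the order of growth of the volume is at issue. The next result settles this and extends the theorem of Milnor \cite{Mi}.

\begin{cor}\label{growth}
Assume that $\ric\geq(n-1)K$. Let $A$ and $A'$ be Borel sets such that $d(x,y)\leq r$ for all $x$ in $A$ and $y$ in $A'$. Then
\[
\vol(A)\,\vol(A')\leq V_K(r)^2.
\]
In particular, if $\ric\geq0$, then $\vol(A)\leq\omega_n\,\mathrm{diam}(A)^n$, and every finitely generated subgroup of $\pi_1(M)$ has polynomial growth of degree at most $n$.
\end{cor}

Lower bounds on the volume of small balls are usually deduced from the Bishop-Gromov inequality, which is not available here. Nevertheless, they hold outside a set of small volume, uniformly in the radius.

\begin{thm}\label{lower}
Assume that $\ric\geq-(n-1)$, and let $A$ be a Borel set of diameter at most $D$. Then, for all $0<r\leq D$ and $0<\varepsilon\leq1$,
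\[
\vol\big(\{x\in A\,|\,\vol(B(x,r))\leq\varepsilon r^n\}\big)\leq C(n,D)\,\varepsilon^{1/(2n)}.
\]
\end{thm}

This gives a version of Gromov's precompactness theorem. We state it together with the extension of Anderson's theorem \cite{An}.

\begin{cor}\label{compact}
Fix $n$, $D$, and $V>0$. Consider the closed reversible Finsler $n$-manifolds with $\ric\geq-(n-1)$, diameter at most $D$, and volume at least $V$.
\begin{enumerate}
\item With their normalized volumes, they form a precompact set in the Gromov-Prokhorov topology.
\item Their fundamental groups fall into finitely many isomorphism classes.
\end{enumerate}
\end{cor}

Finally, we show that there is no relative comparison. A collapsed limit of Riemannian manifolds with a Ricci curvature lower bound carries a measure which again satisfies a curvature bound (see, for instance, \cite{Lo}). In the Finsler case the limit measure can be arbitrary.

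\begin{thm}\label{example}
Let $n\geq3$ and let $\nu$ be any Borel probability measure on $[0,\pi]$. There are reversible Finsler metrics on $S^n$ with $\ric\geq n-1$ which, with their normalized volumes, converge to $([0,\pi],\nu)$ in the measured Gromov-Hausdorff sense. In particular, the condition $\ric\geq n-1$ gives no bound on the doubling constant and no positive lower bound on the first eigenvalue.
\end{thm}

We do not know whether the Gromov-Hausdorff precompactness theorem, with no lower bound on the volume, holds for the Finsler Ricci curvature.

\section{Curvature and Jacobians of Hamiltonian Systems}\label{CJ}

In this section, we recall the canonical frame and compute the Jacobian of the endpoint map. Let $\pi:T^*M\to M$ be the projection and let $\Li$ be the Liouville measure. It is invariant under $\Phi_{t,s}$. On each fibre it induces the Lebesgue measure dual to $\m_x$.

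Fix a trajectory of the flow and let $\gamma$ be its projection. Along it there is a canonical frame $e_1,\dots,e_n,f_1,\dots,f_n$ of $T(T^*M)$ \cite{AgGa}, \cite[Section 3]{Le}. The $e_i$ are vertical and orthonormal with respect to $\ham_{pp}$, and
\[
\dot e_i=f_i,\qquad\dot f_i=-\sum_jR_{ij}e_j.
\]
Here the dot is the Lie derivative along the flow, and the symmetric matrix $R(t)$ represents the curvature operator $\R^t$.

We regard the $e_i$ as covectors on $M$. The vectors $E_i:=\ham_{pp}e_i=-d\pi(f_i)$ form the dual basis of $T_{\gamma(t)}M$. The volume distortion is defined by
\[
e^{v}=\m(E_1,\dots,E_n).
\]
It is a smooth function of time and of the covector. We write $v_t$ for its value at time $t$ along the trajectory. Let $Y(s,t)$ be the matrix solution of
\begin{equation}\label{jacobi}
\partial_t^2Y+R(t)Y=0,\qquad Y(s,s)=0,\qquad\partial_tY(s,s)=I,
\end{equation}
and let $A(s,t)=\det Y(s,t)$.

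\begin{lem}\label{jac}
\begin{enumerate}
\item The Legendre transform $T^*M\to TM$ at time $t$ sends the measure $e^{2v_t}\Li$ to $d\m_x\,d\m(x)$.
\item The endpoint map $(x,p)\mapsto(x,\pi\Phi_{t,s}(x,p))$ has Jacobian
\[
J(s,t)=e^{v_s+v_t}|A(s,t)|
\]
with respect to the measures $\Li$ and $\m\otimes\m$.
\end{enumerate}
\end{lem}

\begin{proof}
Both maps preserve the base point, so it is enough to compute along a fibre. The basis $E_i$ has volume $e^v$, and the dual basis $e_i$ has volume $e^{-v}$. The fibre derivative of the Legendre transform sends $e_i$ to $E_i$. This gives the first claim.

Let $\xi(t)=d\Phi_{t,s}(e_j(s))$ and write $\xi=\sum_i(z_ie_i-y_if_i)$. Since the Lie derivative of $\xi$ vanishes, we have $\dot y=z$ and $\dot z=-Ry$. At time $s$, $y$ vanishes and $z$ is the $j$-th standard basis vector. Therefore
\[
d\pi(\xi(t))=\sum_iY_{ij}(s,t)E_i(t),
\]
and the second claim follows.
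\end{proof}

The next two lemmas concern only the equation (\ref{jacobi}). We state them for symmetric $k\times k$ matrices $R(t)$, since we need both $k=n$ and $k=n-1$. The first is the classical argument of Bishop.

\begin{lem}\label{sturm}
Assume that $\tr R\geq kK$ and that $A(s,\tau)>0$ for $s<\tau<t$. Then $K(t-s)^2\leq\pi^2$, and
\[
\tau\mapsto\frac{A(s,\tau)}{\sn_K(\tau-s)^k}
\]
is non-increasing and at most $1$ on $(s,t)$. It is identically $1$ if and only if $R=KI$ on $(s,t)$.
\end{lem}

\begin{proof}
The matrix $P=(\partial_\tau Y)Y^{-1}$ is symmetric and satisfies $\dot P+P^2+R=0$. The function $u=A^{1/k}$ satisfies $\dot u/u=\tr P/k$. Hence
\[
\frac{\ddot u}{u}=-\frac{\tr R}{k}-\Big(\frac{\tr(P^2)}k-\frac{(\tr P)^2}{k^2}\Big)\leq-K.
\]
Since $u(\tau)/(\tau-s)\to1$ as $\tau\to s$, the Sturm comparison theorem gives the first two claims. If $u=\sn_K(\tau-s)$, then equality holds above. So $P=(\dot u/u)I$, and the Riccati equation gives $R=KI$. The converse is clear.
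\end{proof}

\begin{lem}\label{cross}
Wherever $A(s,t)>0$, we have
\[
\partial_s\partial_t\log A(s,t)=|Y(s,t)^{-1}|^2,
\]
where $|\cdot|$ is the Hilbert-Schmidt norm.
\end{lem}

\begin{proof}
Let primes denote $\partial_t$. The matrix $Z=-\partial_sY$ solves $Z''+RZ=0$, with $Z=I$ and $Z'=0$ at $t=s$. Since $R$ is symmetric, the Wronskians are constant:
\[
Y^TY'-Y'^TY=0,\qquad Y^TZ'-Y'^TZ=-I.
\]
It follows that $Y^T(Z'-Y'Y^{-1}Z)=-I$, and so $(Y^{-1}Z)'=-Y^{-1}(Y^T)^{-1}$. Since $\partial_s\log A=-\tr(Y^{-1}Z)$, the claim follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{PM}

We use the following standard facts about Tonelli Lagrangians on closed manifolds (see \cite{Ma,BeBu}).
\begin{itemize}
\item Minimizers exist and are projections of trajectories of the flow.
\item A proper sub-arc of a minimizer is the unique minimizer between its endpoints, and these endpoints are not conjugate.
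\item The cost is locally Lipschitz, and the minimizer is unique wherever the cost is differentiable. So it is unique for almost every pair of endpoints.
\item Sufficiently short arcs issuing from a given compact subset of $T^*M$ are unique minimizers.
\end{itemize}

Let $\Omega_{s,t}$ be the Borel set of covectors at time $s$ whose arcs on $[s,t]$ are the unique minimizers between their endpoints. The endpoint map is injective on $\Omega_{s,t}$, and its image has full measure. Also $A(s,t)\geq0$ there. By Lemma \ref{jac} and the area formula,
\begin{equation}\label{area}
\int_{M\times M}Q\,d\m\,d\m=\int_{\Omega_{s,t}}Q(\gamma(s),\gamma(t))\,e^{v_s+v_t}A(s,t)\,d\Li
\end{equation}
for every Borel function $Q\geq0$.

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
By Lemma \ref{sturm}, $A(s,t)\leq\sn_K(t-s)^n$ on $\Omega_{s,t}$. By (\ref{area}) and the Cauchy-Schwarz inequality, the left side of (2) is at most
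\[
\sn_K(t-s)^n\Big(\int_{T^*M}a(\dot\gamma(s))^2e^{2v_s}d\Li\Big)^{1/2}\Big(\int_{T^*M}b(\dot\gamma(t))^2e^{2v_t}d\Li\Big)^{1/2}.
\]
The first integral is $\|a\|^2$ by Lemma \ref{jac}. The second is $\|b\|^2$ by the same lemma and the invariance of $\Li$.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(1)$]
Fix a time $s<T$ and a covector $(x,p)$. If $\tau=t-s$ is small, then $\Omega_{s,t}$ contains a neighborhood of $(x,p)$. Let $U$ be a small ball around $(x,p)$ in this neighborhood. Identify vectors and covectors by the Legendre transform, and choose
\[
a=e^{-v_s}\mathbf 1_U,\qquad b=e^{-v_t}\mathbf 1_{\Phi_{t,s}(U)}.
\]
Then (2) becomes $\int_UA(s,t)\,d\Li\leq\sn_K(\tau)^n\Li(U)$. By shrinking $U$, we obtain $A(s,t)\leq\sn_K(\tau)^n$ at $(x,p)$. On the other hand,
\begin{equation}\label{taylor}
Y(s,t)=\tau\Big(I-\frac{\tau^2}{6}R(s)+O(\tau^3)\Big).
\end{equation}
Comparing the terms of order $\tau^{n+2}$ gives $\tr R(s)\geq nK$. The case $s=T$ follows by continuity.
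\end{proof}

\begin{proof}[Proof of $(1)\Leftrightarrow(3)$]
Let $\gamma$ be as in (3), and write $A_{ij}=A(t_i,t_j)$ and $J_{ij}=J(t_i,t_j)$. Let $\rho_{03}$ be the density of $(\gamma_0,\gamma_3)$. By (\ref{area}), the initial covector of $\gamma$ has density $\rho=\rho_{03}J_{03}$ with respect to $\Li$ on $\Omega_{t_0,t_3}$. In particular, $A_{03}>0$ almost surely. So, almost surely, $A(s,t)>0$ for all $s<t$ in $[t_0,t_3]$.

For $i<j$, the pair $(\gamma_i,\gamma_j)$ determines $\gamma$. Since the flow preserves $\Li$, this pair has density $\rho_{ij}=\rho/J_{ij}$. Let $\rho_i$ be the density of $\gamma_i$, and let
\[
\iota_{ij}=\log\frac{\rho_{ij}(\gamma_i,\gamma_j)}{\rho_i(\gamma_i)\rho_j(\gamma_j)}.
\]
The negative part of $\iota_{ij}$ is integrable, and its expectation is $I(\gamma_i;\gamma_j)$. In the following sum the densities $\rho$ and $\rho_i$ cancel, and so do the four factors $e^{v}$:
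\begin{equation}\label{info}
\iota_{03}+\iota_{12}-\iota_{02}-\iota_{13}=\log\frac{A_{02}A_{13}}{A_{03}A_{12}}=\int_{t_0}^{t_1}\!\!\int_{t_2}^{t_3}|Y(s,t)^{-1}|^2\,dt\,ds.
\end{equation}
The second equality is Lemma \ref{cross}. The same lemma with $R=KI$ shows that the last term of (3) equals
\begin{equation}\label{model}
\int_{t_0}^{t_1}\!\!\int_{t_2}^{t_3}\frac{n}{\sn_K(t-s)^2}\,dt\,ds.
\end{equation}

Assume (1). By the inequality of arithmetic and geometric means and Lemma \ref{sturm},
\[
|Y(s,t)^{-1}|^2\geq nA(s,t)^{-2/n}\geq n\,\sn_K(t-s)^{-2}.
\]
So (\ref{info}) is at least (\ref{model}). Moving $\iota_{02}+\iota_{13}$ to the right and taking expectations gives (3).

Conversely, assume that $\tr(\R^{t_0})<nK$ at a covector $(x,p)$. We may take $t_0<T$. By (\ref{taylor}),
\[
|Y(s,t)^{-1}|^2-\frac n{\sn_K(t-s)^2}=\frac{\tr R(s)-nK}{3}+O(t-s).
\]
This is negative for covectors near $(x,p)$ and times $t_0\leq s<t\leq t_3$, provided that $t_3-t_0$ is small. Let the initial covector be uniformly distributed in a small ball around $(x,p)$. All the densities $\rho_{ij}$ and $\rho_i$ are then bounded, so the four mutual informations are finite. Now (\ref{info}) is smaller than (\ref{model}), and (3) fails.
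\end{proof}

\section{Finsler manifolds}\label{FM}

In this section, we prove Theorem \ref{bishop} and Corollaries \ref{average}, \ref{sphere}, and \ref{growth}. For the basic facts of Finsler geometry we refer to \cite{BaChSh,Sh2}.

Let $\m=\vol$ and $\ham=\frac12(F^*)^2$, where $F^*$ is the dual norm. The computations of section \ref{CJ} apply away from the zero section. The operator $\R$ is the Riemann curvature of $F$ \cite{Le,Oh2}, so its trace is the Ricci curvature. The vectors $E_i$ form a parallel orthonormal frame along the geodesic. We take $E_n$ tangent to the geodesic, and then the last row and column of $R$ vanish. The function $v$ is homogeneous of degree zero, and the $S$-curvature is the derivative of $-v$ along geodesics.

Let $\Sigma=\{F^*=1\}$ and let $\phi_\ell$, $\ell\geq0$, be the geodesic flow on $\Sigma$. In polar coordinates $p=\ell u$ with $u$ in $\Sigma$, we have $d\Li=\ell^{n-1}d\ell\,d\lambda(u)$. The map $\phi_\ell$ is injective, and it preserves $\lambda$ as a map onto its image. Let $\alpha(u,\ell)$ be the determinant of the upper left $(n-1)\times(n-1)$ block of $Y(0,\ell)$ along the geodesic issuing from $u$. Let
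\[
G=\{(u,\ell)\,|\,\text{this geodesic is minimizing on }[0,\ell]\}.
\]
It is a closed subset of $\Sigma\times(0,\infty)$. If $\ric\geq(n-1)K$, then Lemma \ref{sturm} gives
\begin{equation}\label{alpha}
0\leq\alpha(u,\ell)\leq\sn_K(\ell)^{n-1}\quad\text{on }G.
\end{equation}

\begin{lem}\label{polar}
For all Borel functions $f\geq0$ on $M$ and $Q\geq0$ on $M\times M$,
\begin{equation}\label{norm}
\int_\Sigma f(\pi u)\,e^{2v(u)}d\lambda(u)=n\omega_n\int_Mf\,d\vol
\end{equation}
and
\begin{equation}\label{pairs}
\int_{M\times M}Q\,d\vol\,d\vol=\int_GQ(\pi u,\pi\phi_\ell u)\,\alpha(u,\ell)\,e^{v(u)+v(\phi_\ell u)}\,d\lambda(u)\,d\ell.
\end{equation}
\end{lem}

\begin{proof}
The Legendre transform sends $\{F^*\leq1\}$ to $\{F\leq1\}$. By Lemma \ref{jac} and the definition of the Busemann volume,
\[
\int_{\{F^*\leq1\}}(f\circ\pi)\,e^{2v}d\Li=\omega_n\int_Mf\,d\vol.
\]
In polar coordinates, this is (\ref{norm}).

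By the Hopf-Rinow theorem, the map $(u,\ell)\mapsto(\pi u,\pi\phi_\ell u)$ sends $G$ onto the complement of the diagonal. It is injective on the set where $\ell$ is smaller than the cut time of $u$, and the rest of $G$ has measure zero. This map is the endpoint map on the time interval $[0,1]$, evaluated at $p=\ell u$. By homogeneity, $A(0,1)=\alpha(u,\ell)/\ell^{n-1}$ at this covector. So (\ref{pairs}) follows from Lemma \ref{jac} and the area formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bishop}]
On $G$ we have $d(\pi u,\pi\phi_\ell u)=\ell$. By (\ref{pairs}) and (\ref{alpha}), the integral to be estimated is at most
\[
\int_0^\infty k(\ell)\,\sn_K(\ell)^{n-1}\int_\Sigma f(\pi u)e^{v(u)}\cdot h(\pi\phi_\ell u)e^{v(\phi_\ell u)}\,d\lambda(u)\,d\ell.
\]
By the Cauchy-Schwarz inequality, the invariance of $\lambda$, and (\ref{norm}), the inner integral is at most $n\omega_n\|f\|_{L^2}\|h\|_{L^2}$.
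\end{proof}

\begin{proof}[Proof of Corollary \ref{average}]
The inequality is Theorem \ref{bishop} with $f=h=1$ and $k=\mathbf 1_{[0,r]}$. For the equality case, Lemma \ref{polar} and the invariance of $\lambda$ show that
\[
V_K(r)\,\vol(M)-\int_M\vol(B(x,r))\,d\vol(x)
\]
is the integral over $\Sigma\times(0,r)$ of
\[
\frac12\,\sn_K(\ell)^{n-1}\big(e^{v(u)}-e^{v(\phi_\ell u)}\big)^2+\big(\sn_K(\ell)^{n-1}-\mathbf 1_G\,\alpha(u,\ell)\big)e^{v(u)+v(\phi_\ell u)}.
\]
Both terms are non-negative. Since $G$ is closed, the integral vanishes if and only if, for all $u$ and all $0<\ell<r$,
\[
v(\phi_\ell u)=v(u),\qquad(u,\ell)\in G,\qquad\alpha(u,\ell)=\sn_K(\ell)^{n-1}.
\]
The first condition says that the $S$-curvature vanishes. The second says that all geodesics of length $r$ are minimizing. Given the second, Lemma \ref{sturm} shows that the third is equivalent to constant flag curvature $K$.
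\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
By the Bonnet-Myers theorem \cite{Au}, $M$ is closed and $B(x,\pi)=M$ for all $x$. Corollary \ref{average} with $K=1$ and $r=\pi$ gives $\vol(M)\leq\vol(S^n)$, together with the description of equality. Applying this bound to the universal cover gives the first claim.

In the case of equality, it follows that $M$ is simply connected. By a theorem of Kim and Yim \cite{KiYi}, a reversible Finsler metric on a closed simply connected manifold with positive constant flag curvature and vanishing $S$-curvature is Riemannian. So $M$ is the round sphere if $F$ is reversible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
By inner regularity, we may assume that $A$ and $A'$ are compact. Theorem \ref{bishop} with $f=\mathbf 1_A$, $h=\mathbf 1_{A'}$, and $k=\mathbf 1_{[0,r]}$ gives
\[
\vol(A)\,\vol(A')\leq V_K(r)\sqrt{\vol(A)\,\vol(A')}.
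\]
This is the first claim. The case $A=A'$ and $K=0$ is the second.

For the last claim we follow \cite{Mi}. Let $\Gamma$ be a subgroup of $\pi_1(M)$ with a finite symmetric generating set, acting on the universal cover. Let $U$ be a small ball in the cover whose translates are disjoint. Let $N(j)$ be the number of elements of $\Gamma$ of word length at most $j$. The union of the corresponding translates of $U$ has diameter at most $c(j+1)$, where $c$ does not depend on $j$. Hence $N(j)\vol(U)\leq\omega_nc^n(j+1)^n$.
\end{proof}

\section{Proof of Theorem \ref{lower} and Corollary \ref{compact}}\label{LB}

We keep the notation of section \ref{FM}. The letter $C$ denotes constants which depend only on $n$ and $D$. The next lemma says that a set of definite volume must contain many pairs of nearby points.

\begin{lem}\label{energy}
Assume that $\ric\geq-(n-1)$. Let $S$ be a Borel set of diameter at most $D$ and let $0<r\leq D$. Then
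\[
\vol(S)^3\leq\frac Cr\int_{\{(x,y)\in S\times S\,|\,d(x,y)\leq r\}}d(x,y)^{1-n}\,d\vol(x)\,d\vol(y).
\]
\end{lem}

\begin{proof}
The volume of $S$ is finite by Corollary \ref{growth}. Let $\psi=e^v\,\mathbf 1_S\circ\pi$. By (\ref{norm}), $\int_\Sigma\psi^2d\lambda=n\omega_n\vol(S)$.

For $w$ in $\Sigma$, let $L(w)$ be the set of $\ell$ in $(0,D]$ such that $w=\phi_\ell u$ for some $u$ with $(u,\ell)$ in $G$. This $u$ is unique, and we denote it by $\phi_{-\ell}w$. Let
\[
\Theta(w)=\int_{L(w)}\theta(w,\ell)\,d\ell,\qquad\theta(w,\ell)=\psi(\phi_{-\ell}w)\,\alpha(\phi_{-\ell}w,\ell).
\]
By (\ref{pairs}) and the invariance of $\lambda$, we have $\vol(S)^2=\int_\Sigma\psi\,\Theta\,d\lambda$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{theta}
\vol(S)^3\leq n\omega_n\int_\Sigma\Theta^2\,d\lambda.
\end{equation}

Divide $(0,D]$ into at most $2D/r$ intervals of length at most $r$, and split the integral defining $\Theta$ accordingly. Another application of the Cauchy-Schwarz inequality gives
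\[
\Theta(w)^2\leq\frac{4D}r\int_{\{\ell,\ell'\in L(w),\ 0<\ell-\ell'\leq r\}}\theta(w,\ell)\,\theta(w,\ell')\,d\ell'\,d\ell.
\]
For such a pair, let $u=\phi_{-\ell}w$ and $\tau=\ell-\ell'$. Then $\phi_{-\ell'}w=\phi_\tau u$, and $(u,\tau)$ is in $G$. By (\ref{alpha}), $\alpha(\phi_\tau u,\ell')\leq C$. By the monotonicity in Lemma \ref{sturm},
\[
\alpha(u,\ell)\leq\Big(\frac{\sinh\ell}{\sinh\tau}\Big)^{n-1}\alpha(u,\tau)\leq C\tau^{1-n}\alpha(u,\tau).
\]
Therefore
\[
\theta(w,\ell)\,\theta(w,\ell')\leq C\tau^{1-n}\,\mathbf 1_G(u,\tau)\,\alpha(u,\tau)\,\psi(u)\,\psi(\phi_\tau u).
\]
For fixed $\ell$ and $\tau$, we change variables from $w$ to $u$, which preserves $\lambda$. The bound no longer depends on $\ell$, which ranges over an interval of length at most $D$. Hence
\[
\int_\Sigma\Theta^2d\lambda\leq\frac Cr\int_{G\cap\{\tau\leq r\}}\tau^{1-n}\,\alpha(u,\tau)\,\psi(u)\,\psi(\phi_\tau u)\,d\lambda(u)\,d\tau.
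\]
By (\ref{pairs}), the last integral is the one in the statement. Combining this with (\ref{theta}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $S$ be the set in the statement and let $\delta=\varepsilon^{1/n}r$. We split the integral in Lemma \ref{energy} at distance $\delta$.

By Theorem \ref{bishop} with $f=h=\mathbf 1_S$ and $k(\ell)=\ell^{1-n}\mathbf 1_{(0,\delta]}(\ell)$, the pairs with $d(x,y)\leq\delta$ contribute at most $C\delta\,\vol(S)$. By the definition of $S$, the pairs with $\delta<d(x,y)\leq r$ contribute at most
\[
\delta^{1-n}\,\varepsilon r^n\,\vol(S)=\delta\,\vol(S).
\]
It follows that $\vol(S)^3\leq C\varepsilon^{1/n}\vol(S)$, as claimed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
We use the criterion of \cite[Proposition 7.1]{GrPfWi}. A family of metric probability spaces $(X,d,\mu)$ of bounded diameter is precompact in the Gromov-Prokhorov topology if, for every $r>0$,
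\[
\mu(\{x\,|\,\mu(B(x,r))\leq\delta\})\to0\quad\text{as }\delta\to0,
\]
uniformly over the family. In our class, $V\leq\vol(M)\leq V_{-1}(D)$ by Corollary \ref{growth}. So Theorem \ref{lower} verifies the criterion, and (1) follows.

For (2) we argue as in \cite{An}. Fix a point $o$ in the universal cover, and let $U$ be the open ball of radius $2D$ around it. The translates of $U$ fill the cover. By \cite[Theorem I.8.10]{BrHa}, $\pi_1(M)$ has a presentation whose generators are the elements $g$ with $gU\cap U\neq\emptyset$ and whose relations have length three.

There is a Borel fundamental domain contained in $B(o,D)$. Its translates by these generators are disjoint, have volume at least $V$, and lie in $B(o,5D)$. By Corollary \ref{growth}, the number of generators is at most $V_{-1}(10D)/V$. Only finitely many groups have such a presentation.
\end{proof}

\section{Proof of Theorem \ref{example}}\label{EX}

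We start from a thin warped product whose warping function is arbitrary. Its Ricci curvature can be negative only in almost radial directions. In a narrow cone around the radial covectors, we replace its Hamiltonian by that of a positively curved metric. This hardly changes distances and volumes.

Let $g_S$ be the round metric on $S^{n-1}$, and let $u$ be a smooth function with compact support in $(0,\pi)$. The measures with density proportional to $(e^{u(t)}\sin t)^{n-1}$ are weakly dense among all probability measures on $[0,\pi]$. So it is enough to treat these.

\subsection*{Two Riemannian metrics}
For small $\delta>0$, there is a smooth metric
\[
g_0=dt^2+\varphi(t)^2g_S,\qquad t\in[\delta,\pi-\delta],
\]
on $S^n$ with sectional curvature at least $1$, such that $\varphi(t)=\delta\sin t$ on $[3\delta,\pi-3\delta]$.

Indeed, on $[\delta,3\delta]$ let $a=\sin(t-\delta)$ and $b=\delta\sin t$, and set
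\[
\varphi=\frac{a+b}2-\chi(a-b).
\]
Here $\chi$ is smooth, even, convex, and equal to $|z|/2$ outside a very small interval. We define $\varphi$ symmetrically at the other end. Since $\chi(z)\geq z\chi'(z)$, we have $\ddot\varphi+\varphi\leq0$. So $\dot\varphi^2+\varphi^2$ is non-increasing on $[\delta,\pi/2]$, and hence at most $1$. These two inequalities say that the curvatures $-\ddot\varphi/\varphi$ and $(1-\dot\varphi^2)/\varphi^2$ are at least $1$.

We take $\delta$ so small that $u$ is supported in $(3\delta,\pi-3\delta)$, and let
\[
g_1=dt^2+e^{2u(t)}\varphi(t)^2g_S.
\]
As $\delta\to0$, the metrics $g_1$ with their normalized volumes converge to the interval $[0,\pi]$ with the required measure.

\subsection*{The Finsler metric}
Fix small numbers $\rho_0,\kappa>0$. Choose a smooth function $\beta:[0,\infty)\to[0,1]$ and a number $\rho_1>0$ such that
\[
\beta=0\text{ on }[0,\rho_1],\qquad\beta=1\text{ on }[\rho_0,\infty),\qquad|\rho\beta'|+|\rho^2\beta''|\leq\kappa.
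\]
Any sufficiently slowly varying cutoff in the variable $\log\rho$ will do. Let
\[
W(t,\rho)=\frac{\rho^2e^{-2\beta(\rho)u(t)}}{\sin^2t}.
\]
If $\kappa$ is small in terms of $\sup|u|$, then $\partial_\rho W>0$ and $\partial_\rho^2W>0$ for $\rho>0$. Also $W$ is a multiple of $\rho^2$ near $\rho=0$.

Write a covector as $p_t\,dt+q$, where $q$ is in $T^*S^{n-1}$, and let $|q|$ be the round norm. For $t$ in $[3\delta,\pi-3\delta]$, the equation
\begin{equation}\label{cosphere}
p_t^2+W(t,|q|/\delta)=1
\end{equation}
defines a smooth, symmetric, strongly convex hypersurface in each cotangent space. Where $u=0$, it is the unit cosphere of $g_0$. Extending by $g_0$, we obtain the unit cosphere bundle of a reversible Finsler metric $F_\delta$ on $S^n$.

The hypersurface (\ref{cosphere}) differs from the unit cosphere of $g_1$ only where $|q|/\delta\leq\rho_0$. There $p_t^2=1-O(\rho_0^2)$ on both. Hence the ratio of $F_\delta$ to the norm of $g_1$ is $1+O(\rho_0^2)$, uniformly in $\delta$. The same then holds for the distances and the Busemann volumes.

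\subsection*{The curvature}
The curvature at a covector depends only on the Hamiltonian near that covector. If $t$ is outside the support of $u$, or if $|q|/\delta<\rho_1$, then the Hamiltonian of $F_\delta$ agrees with that of $g_0$ on a conic neighborhood. So $\ric\geq n-1$ at such unit covectors.

It remains to consider unit covectors with $|q|/\delta\geq\rho_1$ at a point $t=t_0$ of the support of $u$. In the coordinate $\tau=(t-t_0)/\delta$, the unit cosphere bundle of the rescaled metric $\delta^{-1}F_\delta$ is
\[
p_\tau^2+W(t_0+\delta\tau,|q|)=1,
\]
and the covectors in question have $|q|\geq\rho_1$. As $\delta\to0$, these metrics converge smoothly, locally in $\tau$ and uniformly in $t_0$, to a Finsler metric on $\Real\times S^{n-1}$. Its Hamiltonian is a function of $p_\tau$ and $|q|$ alone, so it is a Berwald product of the kind studied in \cite{Sz}.

Both $p_\tau$ and $|q|$ are conserved by the limit flow. Hence its geodesics $(\tau,\vartheta)$ have constant $\dot\tau$ and run through great circles of $S^{n-1}$ at constant speed. In other words, the limit has the same spray as the Riemannian product. The Ricci curvature depends only on the spray, so it equals $(n-2)|\dot\vartheta|^2$. Since $n\geq3$ and $\partial_\rho W>0$, it has a positive lower bound on the compact set of unit covectors with $|q|\geq\rho_1$, uniformly in $t_0$.

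Scaling back, we obtain $\ric\geq c\,\delta^{-2}$ at the remaining unit covectors of $F_\delta$, where $c>0$ does not depend on $\delta$. Therefore $\ric\geq n-1$ everywhere once $\delta$ is small. Letting $\rho_0\to0$, and choosing $\delta$ small enough for each $\rho_0$, proves the convergence statement.

Finally, let $\nu$ give mass $1/2$ to each endpoint of $[0,\pi]$, and consider a point with $t=\pi/2$. The ball of radius $\pi/3$ around it has normalized volume tending to zero, while the ball of twice this radius is eventually the whole sphere. So the doubling constants are unbounded. Next, let $f$ be a fixed smooth function of $t$ which equals $-1$ near $0$ and $1$ near $\pi$. For the normalized volumes, the variance of $f$ tends to $1$ and the integral of $F_\delta^*(df)^2$ tends to $0$. So the first eigenvalues tend to zero. \qed

\end{document}
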